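\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lem}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Er}{\mathcal{E}_{\mathrm{rel}}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
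\newcommand{\bE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ez}{\mathbf{e}_3}
\newcommand{\pt}{\partial_t}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\skp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

\title[The Prodi--Serrin theorem for an undamped plate]{The Ladyzhenskaya--Prodi--Serrin theorem and its endpoint for an undamped elastic plate interacting with the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a three-dimensional viscous incompressible fluid beneath an elastic plate that forms its moving boundary. We prove that a Leray--Hopf solution is infinitely differentiable for positive times, in the fluid and in the plate, if the fluid velocity belongs to $L^r_tL^q_x$ with $2/r+3/q\le1$. The endpoint $L^\infty_tL^3_x$ is included. The plate need not be damped. Its displacement and the initial data are only assumed to have finite energy, so the fluid domain is not known in advance to be Lipschitz. For data in $H^1\times H^3\times H^1$ the solution is moreover unique among all weak solutions. The main step is a hole-filling estimate in time whose constant depends so mildly on the slope of the plate that it forces the slope to be bounded.
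\end{abstract}

\maketitle

\section{Introduction}

\noindent
A Leray--Hopf solution of the three-dimensional Navier--Stokes equations in a fixed domain is smooth if it satisfies the \emph{Ladyzhenskaya--Prodi--Serrin condition} \cite{Pro,Ser,Lad}
\begin{equation}\label{LPS}
u\in L^r(0,T;L^q),\qquad \frac2r+\frac3q\le1,\qquad 3\le q\le\infty .
\end{equation}
The case $q=3$ is due to Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, and to Seregin \cite{Sere} near a flat wall. In this paper we prove the same statement when the upper boundary of the fluid is an \emph{elastic plate} whose motion is part of the solution (Theorem~\ref{thm:1}).

The question goes back to Schwarzacher and Sroczinski \cite{SS}. They proved weak-strong uniqueness for this system when one velocity lies in $L^r_tW^{1,s}_x$ with $r>2$, $s>3$ and obeys a further bound on its time derivative. They traced the need for these assumptions to the lack of a regularity theory under \eqref{LPS}, and they expressed doubt that such a theory holds \cite[Section~1.2]{SS}. There are two evident obstacles. The plate equation by itself does not smooth. In addition, the energy bounds the displacement only in $H^2$ over a two-dimensional set. This norm does not control the slope, and its leading part is invariant under the Navier--Stokes scaling.

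Weak solutions exist until the plate touches the bottom \cite{CDEG,Gra,LR,MS}. Their displacement belongs to $L^2_tH^s_x$ for $s<5/2$ \cite{MS}. The result closest to ours is that of Breit, Mensah, Schwarzacher and Su \cite{BMSS}, which also covers curved shells. They obtain a strong solution from \eqref{LPS} with $r<\infty$, provided that the structure is \emph{viscoelastic} and that the displacement is \emph{assumed} to be in $L^\infty_tC^1_x$. For plates we remove both hypotheses, add the endpoint, and obtain $C^\infty$ regularity. More is known for a two-dimensional fluid. Strong solutions for large data were constructed in \cite{GH} with damping and in \cite{SSu,BMSS2,Liu} without it, and \cite{Liu} also proves a finite gain of derivatives at positive times. That the fluid can smooth an undamped structure is known for linearized problems, whose semigroups are of Gevrey class \cite{BT,AMM}.

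\subsection{Formulation of the problem}
Let $\omega=(\R/2\pi\mathbb Z)^2$. The plate is the graph of a function $\eta(t,\cdot):\omega\to(0,\infty)$, and the fluid fills
\[
\Omega_\eta(t)=\{(x,y)\in\omega\times\R:\ 0<y<\eta(t,x)\}.
\]
We write $u=(u',u_3)$ for the velocity, $\pi$ for the pressure, and
\[
\Pc\eta:=\pt^2\eta+\Delta^2\eta-\gamma\Delta\pt\eta ,\qquad\gamma\ge0,
\]
for the plate operator. Our main interest is the undamped case $\gamma=0$. The system is
\begin{equation}\label{FSI}
\begin{aligned}
&\pt u+u\cdot\nabla u=\Delta u-\nabla\pi,\qquad \di u=0&&\text{in }\Omega_\eta(t),\\
&\Pc\eta=-\ez\cdot(\nabla u+\nabla u^T-\pi\mathbb I)\big|_{y=\eta}(-\nabla\eta,1)&&\text{in }\omega,\\
&u|_{y=0}=0,\qquad u|_{y=\eta}=\pt\eta\,\ez&&\text{in }\omega,
\end{aligned}
\end{equation}
with data $(u,\eta,\pt\eta)(0)=(u_0,\eta_0,\eta_*)$. The mean of $\eta$ is constant in time. With $\norm\cdot$ and $(\cdot,\cdot)$ denoting $L^2$ norms and products, the energy is
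\[
\Ec=\tfrac12\big(\norm u^2+\norm{\pt\eta}^2+\norm{\Delta\eta}^2\big).
\]
A \emph{test pair} $(w,\xi)$ consists of $\xi\in L^\infty_tH^2\cap W^{1,\infty}_tL^2$ and a solenoidal field $w$ with $w,\pt w,\nabla w\in L^\infty_tL^2(\Omega_\eta)$, $w|_{y=0}=0$ and $w|_{y=\eta}=\xi\ez$.

\begin{Definition}\label{def}
Let $\eta\in L^\infty(0,T;H^2)\cap W^{1,\infty}(0,T;L^2)$ with $\gamma\pt\eta\in L^2(0,T;H^1)$ and $\min_{[0,T]\times\omega}\eta>0$. Let $u\in L^\infty(0,T;L^2(\Omega_\eta))\cap L^2(0,T;H^1(\Omega_\eta))$ be solenoidal and satisfy the last line of \eqref{FSI}. We call $(u,\eta)$ a \emph{weak solution} on $[0,T]$ if the following hold.
\begin{enumerate}
\item $(1_{\Omega_\eta}u,\pt\eta)$ is weakly continuous in $L^2$, and the data are attained.
\item For all $0\le t_1<t_2\le T$ and all test pairs on $[t_1,t_2]$,
\begin{equation}\label{weak}
\begin{aligned}
\big[(u,w)+(\pt\eta,\xi)\big]_{t_1}^{t_2}=\int_{t_1}^{t_2}&(u,\pt w+u\cdot\nabla w)-(\nabla u,\nabla w)\\
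&+(\pt\eta,\pt\xi)-(\Delta\eta,\Delta\xi)-\gamma(\nabla\pt\eta,\nabla\xi)\,dt .
\end{aligned}
\end{equation}
\item For $t_1=0$ and all $t_2\in(t_1,T]$,
\begin{equation}\label{energy}
\mathfrak d(t_1,t_2):=\Ec(t_2)-\Ec(t_1)+\int_{t_1}^{t_2}\norm{\nabla u}^2+\gamma\norm{\nabla\pt\eta}^2\,dt\le0 .
\end{equation}
\end{enumerate}
It is a \emph{Leray--Hopf solution} if \eqref{energy} also holds for almost every $t_1$.
\end{Definition}

As usual, the symmetric gradient has been replaced by the full gradient through Korn's identity for fields with vertical boundary values \cite{CDEG}.

\subsection{Main results}

\begin{Theorem}\label{thm:1}
Let $\gamma\ge0$ and let $(u,\eta)$ be a Leray--Hopf solution on $[0,T]$ with
\[
u\in L^r(0,T;L^q(\Omega_\eta)),\qquad \frac2r+\frac3q\le1,\qquad 3\le q\le\infty .
\]
Then $\eta\in C^\infty((0,T]\times\omega)$, and $u$ and $\pi$ are of class $C^\infty$ on $\{0<t\le T,\ 0\le y\le\eta(t,x)\}$.
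\end{Theorem}

The proof does not use the value of the solution at $t=T$. It therefore gives the following criterion, in which no derivative of the displacement appears.

\begin{cor}
If a smooth solution on $[0,T)$ does not extend smoothly to $t=T$, then
\[
\inf_{[0,T)\times\omega}\eta=0\qquad\text{or}\qquad\limsup_{t\uparrow T}\norm{u(t)}_{L^3(\Omega_\eta(t))}=\infty .
\]
\end{cor}

For uniqueness we take data in the usual class for strong solutions:
\begin{equation}\label{data}
u_0\in H^1(\Omega_{\eta_0}),\quad\eta_0\in H^3,\quad\eta_*\in H^1,\quad\di u_0=0,\quad u_0|_{y=0}=0,\quad u_0|_{y=\eta_0}=\eta_*\ez .
\end{equation}

\begin{Theorem}\label{thm:2}
In the situation of Theorem~\ref{thm:1}, assume \eqref{data}. Then every weak solution on an interval $[0,T_1]\subset[0,T]$ with the same data coincides with $(u,\eta)$.
\end{Theorem}

\begin{rem}[Scope]
We work with periodic lateral conditions, as in \cite{GH,BMSS}. This avoids the edges of the container in \cite{SS}, at which smoothness is not to be expected. Absence of contact is part of Definition~\ref{def}. Theorem~\ref{thm:1} holds for all data of finite energy, whereas we prove uniqueness from $t=0$ only under \eqref{data}.
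\end{rem}

\subsection{Analytical strategy \& technical novelties}
The proof has three parts.

\emph{The slope is bounded.} On a time interval of length $\rho$ we compare the solution with a freely oscillating plate above a frozen velocity field. This bounds the dissipation on the interval by the dissipation on the preceding one. The constant is of size $\ell^{3/2}$, where $\ell\approx\log^{1/2}(1/\rho)$ is the slope that the energy allows at this scale. Since $3/2<2$, Widman's hole-filling iteration \cite{Wid} still yields a decay faster than any power of $\log(1/\rho)$, and this suffices to bound the slope. The exponent $3/2$ comes from a trace theorem whose constant is independent of the slope (Lemma~\ref{lem:trace}) and an extension adapted to the local slope (Lemma~\ref{lem:ext}). As a by-product, every weak solution satisfies $\eta\in L^2_tH^{5/2}$, the limiting case of the estimate in \cite{MS}.

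\emph{The coupled system smooths.} After flattening the domain, we treat the plate as a Fourier multiplier in $(t,x)$ acting on the trace of the fluid velocity. Half a time derivative of the velocity is recovered by a variant of Kaplan's test with the Hilbert transform \cite{Kap}. The plate has the right sign for this test when the time frequency $\tau$ and the space frequency $k$ satisfy $|\tau|\ge|k|^2$. In the remaining region the viscosity already controls half a time derivative. We obtain a linear theory with no loss of derivatives in the fluid (Proposition~\ref{pro:lin}).

\emph{The endpoint.} We rescale at the smallest scale on which a Morrey norm of $u$ reaches a given threshold. The limit is an ancient solution in the whole space or beside a rigid wall. It vanishes by the zooming-out argument of Albritton and Barker \cite{AB1}, combined with \cite{ESS,Sere}. Neither a pressure estimate nor a local energy inequality is needed in the moving domain.

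\section{Notation \& preliminary results}

\subsection{Conventions}
We write $\norm\cdot_p$ for $L^p$ norms and $\langle b\rangle=(1+|b|^2)^{1/2}$. Up to Subsection~\ref{ss:change}, $(u,\eta)$ is any weak solution, and implicit constants depend only on $T$, $\gamma$, $\Ec(0)$, and the mean and minimum of $\eta$. In particular, they do not depend on the slope.

Let $\eta^a=e^{a^2\Delta}\eta$ for $0<a\le1$. The energy bound and the heat kernel estimates give
\begin{equation}\label{heat}
\begin{gathered}
|\partial_a\eta^a|+a|\partial_a\nabla\eta^a|\lesssim1,\qquad|\eta-\eta^a|\lesssim a,\\
|\nabla^{n+2}\eta^a|+|\nabla^n\pt\eta^a|\lesssim a^{-1-n}\quad(n\ge0).
\end{gathered}
\end{equation}
Put $L(t)=\norm{\langle\nabla\eta(t)\rangle}_\infty$ and $L_N(t)=\norm{\langle\nabla\eta^{1/N}(t)\rangle}_\infty$. By the maximum principle, $L_N$ increases with $N$ and $L_N\le L$. Cauchy--Schwarz for the Fourier series gives
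\begin{equation}\label{log}
L_N^2\lesssim\log(2N),\qquad L^2\lesssim\log(2+\norm\eta_{H^{5/2}}).
\end{equation}
Finally, for an interval $I$,
\[
\Dc(I)=\int_{I\cap(0,T)}\norm{\nabla u}^2dt,\qquad Z^2=\norm{\nabla u}^2+\norm{\pt\eta}_{H^{1/2}}^2+\norm\eta_{H^{5/2}}^2 .
\]

\subsection{Identities \& estimates}
The first lemma uses a quasiconformal extension of the type introduced by Beurling and Ahlfors \cite{BA}; see also \cite{Sem}.

\begin{lem}\label{lem:trace}
Fix $t$. If $w\in H^1(\Omega_\eta)$ vanishes at $y=0$ and $b=w|_{y=\eta}$, then
\[
\norm b_{H^{1/2}(\omega)}\lesssim\norm{\nabla w},\qquad\norm w_6\lesssim L^{1/4}\norm{\nabla w}.
\]
\end{lem}

\begin{proof}
Vertical integration gives $\norm b\lesssim\norm{\partial_yw}$. To bound the seminorm we may take $w$ smooth up to the boundary. After multiplying $y$ by a small constant we may also assume, by \eqref{heat}, that for each fixed $x_2$ the function $f(x_1,a)=\eta^a(x_1,x_2)$ satisfies
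\[
|\partial_af|,\ a|\partial_1^2f|,\ a|\partial_a\partial_1f|\le\tfrac1{10}.
\]
Define $\Psi(x_1,a)=(x_1+a\partial_1f,\ f-a)$. Then $|\nabla\Psi|^2\lesssim\langle\partial_1f\rangle^2$ and
\[
\det\nabla\Psi=(1+a\partial_1^2f)(\partial_af-1)-\partial_1f\,(\partial_1f+a\partial_a\partial_1f)\le-\tfrac12\langle\partial_1f\rangle^2 .
\]
The first component of $\Psi(\cdot,a)$ is a diffeomorphism of the circle, so $\Psi(\cdot,a)$ parametrizes a graph. By the sign of the determinant these graphs decrease strictly with $a$. They tend to the graph of $\eta(\cdot,x_2)$ as $a\to0$, because $a\partial_1f\to0$ by \eqref{log}. Hence, for $0<a<a_0:=\min(1,\frac12\min\eta)$, the map $\Psi$ is injective into the slice of $\Omega_\eta$ at $x_2$.

Since $|\nabla\Psi|^2\lesssim|\det\nabla\Psi|$, the Dirichlet integral of $w\circ\Psi$ is bounded by that of $w$ on the slice. The trace of $w\circ\Psi$ at $a=0$ is $b(\cdot,x_2)$. The flat trace theorem and integration in $x_2$ give $\sum_k|k_1||\hat b(k)|^2\lesssim\norm{\nabla w}^2$. The same holds for $k_2$.

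For the second estimate apply the Sobolev inequality for $BV$ functions to $1_{\Omega_\eta}|w|^4$. Since $H^{1/2}(\omega)\subset L^4$,
\[
\norm w_6^4\lesssim\norm w_6^3\norm{\nabla w}+L\norm b_4^4\lesssim\norm w_6^3\norm{\nabla w}+L\norm{\nabla w}^4 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:rel}
Let $\zeta$ be smooth and let $(W,\pt\zeta)$ be a test pair on $[t_1,t_2]$. Put $w=u-W$, $b=\pt(\eta-\zeta)$ and $\Er=\frac12(\norm w^2+\norm b^2+\norm{\Delta(\eta-\zeta)}^2)$. Then
\begin{gather*}
\Er(t_2)+\int_{t_1}^{t_2}\norm{\nabla w}^2dt\le\Er(t_1)+\mathfrak d(t_1,t_2)-\int_{t_1}^{t_2}\Rc\,dt,\\
\Rc=(\pt W+u\cdot\nabla W,w)+(\nabla W,\nabla w)+(\Pc\zeta,b).
\end{gather*}
\end{lem}

\begin{proof}
Expand $\Er$. Use \eqref{weak} for $(W,\pt\zeta)$, Reynolds' formula $\frac{d}{dt}\frac12\norm W^2=(W,\pt W+u\cdot\nabla W)$, and $\frac d{dt}(\Delta\eta,\Delta\zeta)=(\pt\eta,\Delta^2\zeta)+(\Delta\eta,\Delta\pt\zeta)$. This gives the assertion as an equality with the additional term $\gamma\int\norm{\nabla b}^2$ on the left.
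\end{proof}

\subsection{A solenoidal extension}
Let $\theta$ be smooth with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$. For dyadic $N$ set
\[
\theta_N=\theta\bigg(\frac{N(\eta^{1/N}-y)}{C_1\langle\nabla\eta^{1/N}\rangle}\bigg),
\]
where $C_1\ge2N|\eta-\eta^{1/N}|$ is a fixed positive constant. Then $\theta_N=1$ near the plate. In $\Omega_\eta$ it is supported in a layer $\Sigma_N=\{\eta-y\le CL_N/N\}$. By \eqref{heat},
\begin{equation}\label{thetaN}
|\nabla\theta_N|\lesssim N,\qquad|\nabla^2\theta_N|+|\pt\theta_N|\lesssim N^2 .
\end{equation}
Fix a dyadic $N_*$ such that $\Sigma_N$ stays away from the bottom for $N\ge N_*$. Let $P_{N_*}$ be the projection onto the frequencies $0<|k|\le N_*$. For $N>N_*$ let $P_N$ be the projection onto $N/2<|k|\le N$. For $\xi$ of mean zero define
\[
\Theta=\sum_{N\ge N_*}\theta_N\nabla\Delta^{-1}P_N\xi,\qquad E\xi=(-\partial_y\Theta,\ \di_x\Theta).
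\]
The field $E\xi$ is solenoidal, vanishes at the bottom and equals $\xi\ez$ on the plate. If $\xi$ has bounded spectrum and is Lipschitz in time, then $(E\xi,\xi)$ is a test pair.

\begin{lem}\label{lem:ext}
\begin{enumerate}
\item $\norm{E\xi}\lesssim\norm\xi$ and $\norm{\nabla E\xi}^2\lesssim L\norm\xi_{H^{1/2}}^2$.
\item If $\xi$ has spectrum in $|k|\le N$, then
\[
\norm{\nabla E\xi}^2+\norm{\pt\Theta}^2\lesssim L_N\big(\norm\xi_{H^{1/2}}^2+\norm{\pt\xi}^2_{H^{-3/2}}\big).
\]
Moreover, for $w\in H^1(\Omega_\eta)$ with $w|_{y=0}=0$ and $w|_{y=\eta}=b\ez$,
\begin{equation}\label{curl}
(\pt(E\xi),w)=(\pt\Theta,\partial_yw'-\nabla_xw_3)-(b\nabla\eta,\nabla\Delta^{-1}\pt\xi).
\end{equation}
\item If $\xi=P_N\xi$ and $\norm\xi+N^{-2}\norm{\pt\xi}\lesssim1$, then $\norm{E\xi}\lesssim(L_N/N)^{1/2}$, and
\[
R[\xi]:=(u,\pt(E\xi)+u\cdot\nabla E\xi)-(\nabla u,\nabla E\xi)
\]
satisfies $|R[\xi]|\lesssim L_NN^{1/2}\norm{\nabla u}+L_N^2\norm{\nabla u}^2$.
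\end{enumerate}
\end{lem}

\begin{proof}
Put $\xi_N^*=\sum_{n=0}^2N^{1-n}|\nabla^{n+1}\Delta^{-1}P_N\xi|$. Then $\norm{\xi^*_N}+N^{-1}\norm{\xi_N^*}_\infty\lesssim\norm{P_N\xi}$. By \eqref{thetaN},
\[
|E\xi|\lesssim\sum_N\xi_N^*1_{\Sigma_N},\qquad|\nabla E\xi|\lesssim\sum_NN\xi_N^*1_{\Sigma_N},\qquad|\pt\Theta|\lesssim\sum_NN\big(\xi_N^*+N^{-2}(\pt\xi)_N^*\big)1_{\Sigma_N}.
\]
Integrating first in $y$, we find
\[
\Big\|\sum_NN\xi_N^*1_{\Sigma_N}\Big\|^2\lesssim\sum_{N\le N'}L_{N'}\Big(\frac N{N'}\Big)^{1/2}N^{1/2}\norm{\xi_N^*}\,N'^{1/2}\norm{\xi_{N'}^*}.
\]
Schur's test gives the bounds on $\nabla E\xi$ and $\pt\Theta$. The bounds on $E\xi$ follow from $\norm{\xi^*_N1_{\Sigma_N}}\lesssim(L_N/N)^{1/2}\norm{P_N\xi}$. Identity \eqref{curl} is an integration by parts.

For (3) use \eqref{curl} with $w=u$. The terms containing $\pt\Theta$ and the viscous term are bounded by (2). The boundary term is at most $CN\norm{P_N(\pt\eta\nabla\eta)}$. Functions in $H^1\cap L^\infty$ are multipliers on $H^{1/2}(\omega)$, so Lemma~\ref{lem:trace} gives
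\[
\norm{P_N(\pt\eta\nabla\eta)}\lesssim N^{-1/2}\norm{\pt\eta\nabla\eta^{1/N}}_{H^{1/2}}+\norm{\pt\eta}_4\norm{\nabla(\eta-\eta^{1/N})}_4\lesssim L_NN^{-1/2}\norm{\nabla u}.
\]
For the convective term we use the vertical Poincar\'e inequality in $\Sigma_N$:
\[
\int_{\Sigma_N}|u|^2N\xi_N^*\lesssim L_N\norm{\pt\eta}_4^2+N^2\int_{\Sigma_N}|u-\pt\eta\,\ez|^2\lesssim L_N^2\norm{\nabla u}^2.\qedhere
\]
\end{proof}

\subsection{The plate of an arbitrary weak solution}
Put $e_N^2=\norm{P_N\pt\eta}^2+\norm{P_N\Delta\eta}^2$. The first estimate below is obtained, as in \cite{MS}, by testing with the displacement.

\begin{prop}\label{pro:plate}
For every interval $I\subset[0,T]$ and every $t\in[1/N,T]$,
\begin{align}
\int_IZ^2\,dt&\lesssim\Dc(I)+|I|^{1/2},\label{equi}\\
e_N(t)&\lesssim\log(2N)\,\Dc\big((t-\tfrac1N,t)\big)^{1/2}+N^{-1/4}.\label{tail}
\end{align}
For $t<1/N$, \eqref{tail} holds with $e_N(0)$ added on the right. In particular $\eta\in L^2(0,T;H^{5/2})$, and $L\in L^p(0,T)$ for all $p<\infty$.
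\end{prop}

\begin{proof}
Test \eqref{weak} with $(E\xi,\xi)$, where $\xi=N^2P_N\eta$. The term with $\gamma$ is the time derivative of a bounded quantity. Dividing by $N$ and using Lemma~\ref{lem:ext}(3), \eqref{log} and $\Dc\lesssim1$, we get
\[
N\int_I\norm{\Delta P_N\eta}^2\lesssim N\int_I\norm{P_N\pt\eta}^2+\frac1N+\log(2N)\Big(\frac{|I|^{1/2}}{N^{1/2}}+\frac{\Dc(I)}N\Big).
\]
Sum over $N>|I|^{-1/2}$ and apply Lemma~\ref{lem:trace}. By the energy bound, the lower frequencies contribute at most $C|I|^{1/2}$. This proves \eqref{equi}.

Next let $\zeta$ solve $\pt^2\zeta+\Delta^2\zeta+\gamma\Delta\pt\zeta=0$ backward in time with $(\zeta,\pt\zeta)(t)=P_N(\eta,\pt\eta)(t)$. Before time $t$ we have $\norm{\Delta\zeta}+\norm{\pt\zeta}+N^{-2}\norm{\pt^2\zeta}\lesssim e_N(t)$. Testing with $\xi=\pt\zeta$ gives
\[
\frac d{dt}\big[(\pt\eta,\pt\zeta)+(\Delta\eta,\Delta\zeta)+(u,E\pt\zeta)\big]=R[\pt\zeta].
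\]
Let $I=(t-1/N,t)$ and $t'\in I$, $t'\ge0$. Integrating from $t'$ to $t$ and dividing by $e_N(t)$, we obtain
\[
e_N(t)\lesssim e_N(t')+N^{-1/4}+\log(2N)\Dc(I)^{1/2}.
\]
If $t<1/N$, take $t'=0$. Otherwise note that the mean of $e_N^2$ over $I$ is at most $C\int_IZ^2$, and use \eqref{equi}. The assertion on $L$ follows from \eqref{log}.
\end{proof}

\subsection{Change of variables}\label{ss:change}
Let $\Omega=\omega\times(0,1)$, with vertical variable $z$, and put $d=1-z$. The letter $K$ denotes any operator from functions on $\omega$ to functions on $\Omega$ that is a finite sum of Fourier multipliers $P(z)m(dk)$, with $P$ a polynomial and $m$ a Schwartz function. Young's inequality, Plancherel's theorem and interpolation give
\begin{equation}\label{K}
\sup_z\norm{Kb}_{L^p(\omega)}\lesssim\norm b_p\quad(1\le p\le\infty),\qquad\norm{Kb}_{H^\alpha(\Omega)}\lesssim\norm b_{H^{\alpha-1/2}}\quad(0\le\alpha\le1).
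\end{equation}
We flatten the domain with the regularized map
\[
\Phi(t,x,z)=(x,\varphi(t,x,z)),\qquad\varphi=z\,\eta^{\kappa d},\qquad J=\partial_z\varphi .
\]
By \eqref{heat}, $J=\eta^{\kappa d}+O(\kappa)$. We fix $\kappa>0$ so small that $J\ge\frac12\min\eta$. Put $Y=(\nabla\varphi,d\nabla^2\varphi)$. Then $|Y|\lesssim L$ and
\begin{equation}\label{Y}
Y=K(\eta,\nabla\eta),\qquad(\nabla^2\varphi,d\nabla^3\varphi)=K(\eta,\nabla\eta,\nabla^2\eta),\qquad(\pt\varphi,d\nabla\pt\varphi)=K\pt\eta .
\end{equation}
A \emph{coefficient} is a polynomial in $Y$ and $1/J$.

As in \cite{SS}, velocities are transported by the Piola transform, which preserves solenoidality. We define $v$ by
\[
u\circ\Phi=Av:=\big(v'/J,\ v_3+\nabla_x\varphi\cdot v'/J\big).
\]
Let
\[
V=\{v\in H^1(\Omega):\ \di v=0,\ v|_{z=0}=0,\ v'|_{z=1}=0\},\qquad\Tr v=v_3|_{z=1},\qquad Dv=(\nabla v,v'/d).
\]
By Hardy's inequality, $\norm{Dv}$ is an equivalent norm on $V$. Derivatives of $A$ and $A^{-1}$ act only on horizontal components. Hence $\nabla(Av)$ is a coefficient times $Dv$, and the Piola transform and its inverse are bounded in $H^1$ by a power of $L$.

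We also need a flat extension. For $\xi$ of mean zero put
\[
E_0\xi=(-\partial_z\Theta_0,\di_x\Theta_0),\qquad\Theta_0=(3z^2-2z^3)e^{d^2\Delta}\nabla\Delta^{-1}\xi .
\]
Then $\Tr E_0\xi=\xi$, $\norm{E_0\xi}\lesssim\norm\xi_{H^{-1/2}}$ and $\norm{DE_0\xi}\lesssim\norm\xi_{H^{1/2}}$. Since $v-E_0\Tr v\in H^1_0$, smooth fields are dense in $V$.

The Piola transforms of smooth fields $\psi$ with values in $V$ are admissible in \eqref{weak}. By the chain rule, the system becomes $\pt\eta=\Tr v$ and
\begin{equation}\label{flat}
\Lc(v,\eta)=\Nc(v,v),
\end{equation}
where
\begin{align*}
\skp{\Lc(v,\zeta)}\psi&=\skp{\pt(Mv)}\psi+(\bA Dv,D\psi)+\skp{\Pc\zeta}{\Tr\psi},\\
\skp{\Nc(v,w)}\psi&=\big(Av,\ J(\pt A)\psi+(w-\pt\varphi\,\ez)\cdot\nabla(A\psi)\big).
\end{align*}
Here $M=JA^TA$, and $(\bA Dv,D\psi)$ is the transformed Dirichlet form. In $\Nc(v,w)$ we replace the function $\pt\eta$, on which $\pt\varphi$ and $\pt A$ depend linearly, by $\Tr w$. By \eqref{Y},
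\begin{equation}\label{N}
\skp{\Nc(v,w)}\psi=\big(\bB(v\otimes\Kc w),D\psi\big),\qquad\Kc w=(w,K\Tr w).
\end{equation}
The entries of $M$, $\bA$ and $\bB$ are coefficients. The operator $\Kc$ commutes with translations in $(t,x)$. On $V$ it is bounded for the $H^1$ norm, and also for the $L^2$ norm, because $\di w=0$ gives $\norm{\Tr w}_{H^{-1/2}}\lesssim\norm w$.

\subsection{The linear problem in a given geometry}\label{ss:lin}
In this subsection the coefficients come from a given $\eta$ with $J\ge c>0$ and
\begin{equation}\label{G}
\eta\in L^\infty_tH^{2+\sigma}\cap W^{1,\infty}_tH^\sigma,\qquad0<\sigma\le\tfrac14 .
\end{equation}
Constants may depend on these norms. The slope is now bounded, so $M\ge c\,\mathbb I$ and $(\bA Dv,Dv)\ge c\norm{Dv}^2$ on $V$.

We assume that $\eta$ is defined for all $t\in\R$ and is constant for large $|t|$. A function given on a bounded interval is brought into this form by Seeley's extension \cite{See}, followed by a smooth convex interpolation in time to its mean value. This preserves all the regularity used below. It also preserves the positivity of $J$ if it is done close to the interval, since $J$ is uniformly continuous and linear in $\eta$.

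\subsubsection*{Function spaces}
Let $(\tau,k)$ be dual to $(t,x)$ and let $\Lambda=(\tau^2+|k|^4)^{1/4}$. On $\R\times\omega$ and on $\R\times\Omega$, let $\Hc^s$ be the space with norm $\norm{\langle\Lambda\rangle^sf}$. No regularity in $z$ is involved. For $|s|<1$, multiplication by the indicator function of a time interval is uniformly bounded on $\Hc^s$.

Let $Q_j$, $j\ge0$, be the usual smooth real multipliers supported in $2^{j-1}\le\Lambda\le2^{j+1}$ (in $\Lambda\le2$ if $j=0$), normalized by $\sum Q_j^2=1$. For $s\ge0$ define $\Vc^s\subset L^2(\R;V)$ and $\Fc^s\subset L^2(\R;V')$ by
\[
\norm v_{\Vc^s}=\norm{Dv}_{\Hc^s}+\norm v_{\Hc^{s+1}},\qquad\norm F_{\Fc^s}^2=\norm F^2_{L^2V'}+\sum_j4^{js}\norm{Q_jF}^2_{(\Vc^0)'} .
\]
Thus $\Fc^0=L^2(\R;V')$. An element of $\Fc^0$ of the form
\begin{equation}\label{forces}
\psi\mapsto(F_0,D\psi)+\skp f\psi+\skp g{\Tr\psi},\qquad F_0\in\Hc^s,\quad f\in\Hc^{s-1},\quad g\in\Hc^{s-1/2},
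\end{equation}
belongs to $\Fc^s$. Spaces on time intervals are defined by restriction. Put $\bE=L^\infty_tL^2\cap L^2_tH^1$. For $h=(h_0,h')\in\R\times\R^2$ let $|h|=|h_0|^{1/2}+|h'|$, let $T_h$ be the translation by $h$ in $(t,x)$, and let $\delta_h=T_h-1$. We have
\begin{gather}
\sup_z\norm v_{\Hc^{s+1/2}(\R\times\omega)}\lesssim\norm v_{\Vc^s},\qquad\norm v_{L^5(\R\times\Omega)}\lesssim\norm v_{\Vc^{1/2}},\label{emb}\\
\norm v_\bE+|h|^{-s}\norm{\delta_hv}_\bE\lesssim\norm v_{\Vc^s}\qquad(0<s<1),\label{diff}\\
\norm{v\otimes\Kc w}_{\Hc^{s'}}\lesssim\norm v_{\Vc^s}\norm w_{\Vc^s}\qquad\big(s\ge\tfrac12;\ \ s'=s\ \text{ or }\ s'<\min(2s-\tfrac12,s+\tfrac12)\big).\label{prod}
\end{gather}
Indeed, the first bound follows from $\sup_z|f|^2\le2\norm f_{L^2_z}\norm{\partial_zf}_{L^2_z}$ for $f(0)=0$. The variables $(t,x)$ have homogeneous dimension $4$, so $\Vc^{1/2}\subset L^2_z\Hc^{3/2}\cap L^\infty_z\Hc^1\subset L^5_z\Hc^{6/5}\subset L^5$. Bernstein's inequality in time gives $\norm{Q_jv}_\bE\lesssim\norm{Q_jv}_{\Vc^0}$, and \eqref{diff} follows by summation. Finally, \eqref{prod} is the Sobolev product rule in dimension $4$, applied for each $z$ to $v\in L^\infty_z\Hc^{s+1/2}$ and $\Kc w\in L^2_z\Hc^{s+1}$.

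\subsubsection*{The coefficients}
By \eqref{K} and \eqref{Y}, $\pt\varphi$ and $\nabla^2\varphi$ are bounded in $H^{1/2+\sigma}(\Omega)$. So $\nabla\pt\varphi$ is bounded in the dual of $H^{1/2-\sigma}(\Omega)$. Smooth functions of $\nabla\varphi$ lie in $W^{1,3}\cap L^\infty$ and therefore multiply $H^\alpha(\Omega)$ for $0\le\alpha\le1$. Since $H^{1-\sigma}\cdot H^1\subset H^{1/2-\sigma}$, for almost every $t$ we have
\begin{equation}\label{dtM}
|\skp{(\pt M)v}w|\lesssim\norm v_{H^{1-\sigma}}\norm w_{H^1}.
\end{equation}

Put $s_*=(1+\sigma)/2$. We call $s\ge0$ \emph{admissible} in each of the following cases:
\begin{enumerate}
\item[(a)] $s\le s_*$;
\item[(b)] $s<m-1$ for some $m>2$ such that $\eta-\mathrm{const}\in\Hc^{m+1}$.
\end{enumerate}

\begin{lem}\label{lem:comm}
Let $s$ be admissible. There is $\vartheta\in(0,1)$ such that, with $\beta_-=\max(\beta-\vartheta,0)$, every coefficient $\fa$ and every $\alpha\le s$ satisfy
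\begin{align*}
\sum_j4^{j\alpha}\norm{[Q_j,\fa]f}^2&\lesssim\norm f^2_{\Hc^{\alpha_-}},\\
\sum_j4^{j(\alpha+1)}\norm{[Q_j,\fa]v}^2&\lesssim\norm v^2_{\Hc^{(\alpha+1)_-}}+\norm{Dv}^2_{\Hc^{\alpha_-}}\qquad(v\in L^2(\R;V)).
\end{align*}
The same holds for $Q_j'=4^{-j}\pt Q_j$ in place of $Q_j$. Consequently $\fa$ maps $\Hc^s$ to $\Hc^s$ and $\Vc^s$ to $\Hc^{s+1}$.
\end{lem}

\begin{proof}
Let $j\ge1$, and let $S$ be a smooth even cut-off to $\Lambda\le2^{j-3}$. Then
\[
[Q_j,\fa]f=[Q_j,\fa](f-Sf)+Q_j\big((\fa-S\fa)Sf\big).
\]
We shall choose $\vartheta$ so that $\norm{\delta_h\fa}_\infty\lesssim|h|^{2\vartheta}$. The first term is then at most $C2^{-j(2\vartheta+\beta_-)}\norm f_{\Hc^{\beta_-}}$. With $\beta=\alpha$ or $\alpha+1$ this suffices, and it remains to bound the second term.

In case (a) take $\vartheta=\sigma/2$, so that $\alpha_-\le1/2$. Interpolation in \eqref{G} gives
\[
\norm{\delta_h^n(\eta,\nabla\eta)}_{L^\infty_tH^{1+\sigma-\beta}}\lesssim|h|^\beta\qquad(0\le\beta\le n,\ n=1,2).
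\]
Combine this with \eqref{K} and the Sobolev embeddings, using $|\delta_h\fa|\lesssim|\delta_hY|$ and $\norm{\delta_h^2\fa}\lesssim\norm{\delta_h^2Y}+\norm{\delta_hY}_4^2$. We obtain
\[
\norm{\delta_h\fa}_{L^\infty_{t,z}L^p_x}\lesssim|h|^{\sigma+2/p}\quad(4\le p\le\infty),\qquad\norm{\delta_h^2\fa}_{L^\infty_tL^2(\Omega)}\lesssim|h|^{3/2+\sigma}.
\]
The kernel of $S$ is even, so $\fa-S\fa$ obeys both bounds with $|h|=2^{-j}$. Taking $2/p=\alpha_-$ and using the Sobolev embedding in $x$, we get
\[
\norm{(\fa-S\fa)Sf}\lesssim2^{-j(\sigma+\alpha_-)}\norm f_{\Hc^{\alpha_-}}.
\]
The trace theorem on horizontal planes and Bernstein's inequality in $x$ give
\[
\norm{Sv}_{L^2_tL^\infty}\lesssim j2^{j(1/2-\alpha_-)}\norm{Dv}_{\Hc^{\alpha_-}},\qquad\text{so}\qquad\norm{(\fa-S\fa)Sv}\lesssim j2^{-j(1+\sigma+\alpha_-)}\norm{Dv}_{\Hc^{\alpha_-}}.
\]

In case (b), $\Hc^m(\R\times\omega)$ is stable under composition with smooth functions. Hence $\fa-\mathrm{const}\in L^\infty_z\Hc^m$, and we may take $2\vartheta<\min(m-2,1)$. Bernstein's inequality in $(t,x)$ gives
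\[
2^{j\beta}\norm{(\fa-S\fa)Sf}\lesssim j2^{j(\max(\beta,2+\vartheta)-m)}\norm f_{\Hc^{\beta_-}}.
\]
This is summable for $\beta\le s+1<m$.
\end{proof}

\subsubsection*{Cut-offs in time}
Let $\Lc(v,\zeta)=F$ with $(v,\zeta)\in L^2_t(V\times H^2)$ and $\pt\zeta=\Tr v$. Let $\zeta^\circ$ be $\zeta$ minus its mean, and let $\chi=\chi(t)$ be smooth with $\chi'$ compactly supported. Then
\begin{equation}\label{loc}
\Lc(\chi v+\chi'E_0\zeta^\circ,\chi\zeta^\circ)=\chi F+F^\chi ,
\end{equation}
where $F^\chi$ has the form \eqref{forces} with
\[
F_0=\bA D(\chi'E_0\zeta^\circ),\qquad f=\chi'Mv+\pt(M\chi'E_0\zeta^\circ),\qquad g=2\chi'\pt\zeta+\chi''\zeta^\circ-\gamma\chi'\Delta\zeta .
\]
By \eqref{dtM}, $F^\chi\in\Fc^0$. By Lemma~\ref{lem:comm}, for admissible $s'\in[s,s+1]$,
\begin{equation}\label{locreg}
(v,\zeta)\in\Vc^s\times\Hc^{s+5/2}\ \text{ near }\operatorname{supp}\chi'\quad\Longrightarrow\quad\chi'E_0\zeta^\circ\in\Vc^{s'}\ \text{ and }\ F^\chi\in\Fc^{s'}.
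\end{equation}

\begin{prop}\label{pro:lin}
Let $I=(-\infty,t_2)$, and let $F\in L^2(I;V')$ vanish for $t<t_1$.
\begin{enumerate}
\item There is exactly one pair $(v,\zeta)\in L^2(I;V\times H^2)$ that vanishes for $t<t_1$ and satisfies $\pt\zeta=\Tr v$ and $\Lc(v,\zeta)=F$. We write $v=\Sc F$. For a fixed large $\lambda$,
\begin{equation}\label{linen}
\norm v^2_{\bE(I)}\lesssim\sup_{t<t_2}\int_{t_1}^te^{-2\lambda t'}\skp Fv\,dt'\lesssim\norm F^2_{L^2(I;V')}.
\end{equation}
\item If $s$ is admissible, then $\norm v_{\Vc^s(I)}+\norm\zeta_{\Hc^{s+5/2}(I)}\lesssim\norm F_{\Fc^s(I)}$.
\end{enumerate}
The constants are uniform for $t_1,t_2$ in a bounded set.
\end{prop}

\begin{proof}
\emph{Step 1: existence.} Extend $F$ to $\R$ with compact support, in $\Fc^s$ in case (2). Use Galerkin's method with smooth fields whose span is dense in $\{\psi\in V:\Tr\psi\in H^2\}$. The approximations satisfy
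\[
\frac12\frac d{dt}\big[(Mv,v)+\norm{\pt\zeta}^2+\norm{\Delta\zeta}^2\big]+(\bA Dv,Dv)+\frac12\skp{(\pt M)v}v\le\skp Fv .
\]
By \eqref{dtM}, the last term on the left is at most $\varepsilon\norm{Dv}^2+C_\varepsilon\norm v^2$ in absolute value. Multiply by $e^{-2\lambda t}$, integrate, and pass to the weak limit. This gives a solution on $\R$ that satisfies \eqref{linen} and $e^{-\lambda t}(v,\zeta)\in L^2(\R;V\times H^2)$.

\emph{Step 2: regularity.} Consider any solution on $\R$ with this last property, for any $\lambda>0$. Replace $(v,\zeta,F)$ by $e^{-\lambda t}(v,\zeta,F)$. Then $(\lambda+i\tau)\hat\zeta=\widehat{\Tr v}$. For every $\psi\in L^2(\R;V)$ with bounded spectrum in $(\tau,k)$ we have, with products taken over space-time,
\begin{equation}\label{weighted}
\skp{(\pt+\lambda)(Mv)}\psi+(\bA Dv,D\psi)+\skp{\mathfrak p\Tr v}{\Tr\psi}=\skp F\psi .
\end{equation}
Here $\mathfrak p$ is the multiplier
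\[
\mathfrak p(\tau,k)=\lambda+i\tau+\gamma|k|^2+\frac{|k|^4}{\lambda+i\tau}.
\]
It satisfies $\operatorname{Re}\mathfrak p\ge0$ everywhere, and $\tau\operatorname{Im}\mathfrak p\ge0$ on $\{|\tau|\ge|k|^2\}$. Let $\Pi$ be the projection onto this set. Put $v_j=Q_jv$, $n_j=\norm{Dv_j}+2^j\norm{v_j}$ and
\[
c_j=\norm{Q_jF}_{(\Vc^0)'}+\norm{[Q_j,\bA]Dv}+2^j\big(\norm{[Q_j,M]v}+\norm{[Q_j',M]v}\big)+4^{-j}n_j .
\]

First take $\psi=Q_jv_j$. Up to errors $O(c_jn_j)$, the number $\skp{\pt(Mv)}\psi$ equals $(M\pt v_j,v_j)$, and it also equals $-(Mv_j,\pt v_j)$. Since $M$ is symmetric, it is $O(c_jn_j)$. The term $\lambda(Mv,\psi)$ is $O(c_jn_j)$ as well, and the plate term is nonnegative. Hence
\[
\norm{Dv_j}^2\lesssim c_jn_j .
\]
Next take $\psi=4^{-j}\Pi\pt Q_jv_j$. The plate term is again nonnegative, so
\[
4^{-j}(M\pt v_j,\Pi\pt v_j)\le C(c_j+\norm{Dv_j})n_j .
\]
Now $\norm{(1-\Pi)\pt v_j}\le\norm{\Delta_xv_j}\lesssim2^j\norm{Dv_j}$, so we may drop $\Pi$ on the left. Moreover $n_j^2\lesssim4^{-j}\norm{\pt v_j}^2+\norm{Dv_j}^2$. Together these inequalities give
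\[
n_j\lesssim c_j .
\]
The sum $\sum4^{j\alpha}n_j^2$ is finite for $\alpha=-1$. By Lemma~\ref{lem:comm}, a bound for $\alpha-\vartheta$ implies a bound for $\alpha$, as long as $\alpha\le s$. After finitely many steps, $\norm v_{\Vc^s}\lesssim\norm F_{\Fc^s}+\norm v_{L^2V}$.

By \eqref{emb}, $\Tr v\in\Hc^{s+1/2}$, and therefore $\Pi\zeta\in\Hc^{s+5/2}$. For the other part test \eqref{weighted} with $E_0\xi$, where $\Pi\xi=0$. For such $\xi$ we have $\norm{E_0\xi}_{\Vc^0}\lesssim\norm\xi_{\Hc^{1/2}}$. Lemma~\ref{lem:comm} then shows that $(1-\Pi)\mathfrak p\Tr v\in\Hc^{s-1/2}$. Since
\[
|k|^4\hat\zeta=(\mathfrak p-\lambda-i\tau-\gamma|k|^2)\widehat{\Tr v},
\]
we conclude that $(1-\Pi)\zeta\in\Hc^{s+5/2}$, with the corresponding bound.

\emph{Step 3: uniqueness.} Let $F=0$ and $t_3<t_2$. Apply \eqref{loc} with $\chi=1$ for $t\le t_3$ and $\chi=0$ near $t_2$. We get a compactly supported solution $\tilde v$ whose force $F^\chi\in\Fc^0$ vanishes for $t<t_3$. By Step 2, $v_\lambda=e^{-\lambda t}\tilde v\in\Vc^0$.

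Test \eqref{weighted} with frequency truncations of $v_\lambda$, drop the plate term and pass to the limit. By density, $\skp{\pt(Mv_\lambda)}{v_\lambda}=\frac12\skp{(\pt M)v_\lambda}{v_\lambda}$. So \eqref{dtM} gives
\[
\norm{Dv_\lambda}\lesssim\norm{e^{-\lambda t}F^\chi}_{L^2V'}\lesssim e^{-\lambda t_3},
\]
uniformly for large $\lambda$. Letting $\lambda\to\infty$ shows that $v=0$ for $t<t_3$.
\end{proof}

We write $\Sc_\bB G$ for $\Sc$ applied to the force $\psi\mapsto(\bB G,D\psi)$. The operator $\Sc_\bB$ maps $L^2$ to $\bE$, and it maps $\Hc^s$ to $\Vc^s$ for admissible $s$.

\subsection{A Liouville theorem}
For a function $f$ on $\R^3$ put
\[
[f]_\rho=\sup_{X\in\R^3}\rho^{-1/5}\norm f_{L^{5/2}(B_\rho(X))}.
\]
Suppose that $[f]_\rho\le\varepsilon$ for all $\rho\le\rho_0$. The Fefferman--Phong inequality \cite{CF}, applied after a partition of unity at scale $\rho_0$, gives
\begin{equation}\label{FP}
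\norm{fw}_p\le C_p\,\varepsilon\big(\norm{\nabla w}_p+\rho_0^{-1}\norm w_p\big),\qquad1<p<\tfrac52 .
\end{equation}

Let $\Oc$ be $\R^3$ or a half-space with $0\in\partial\Oc$, and let $\mathcal C=(-1,0)\times(B_1\cap\Oc)$. A solution $(U,\pi)$ of the Navier--Stokes equations in $\mathcal C$ is called \emph{suitable} if
\[
U\in L^\infty_tL^2\cap L^2_tH^1,\qquad\pt U,\ \nabla^2U,\ \pi,\ \nabla\pi\in L^{3/2}_tL^{9/8},
\]
if $U=0$ on $\partial\Oc$, and if the local energy inequality holds up to $\partial\Oc$. We use the following known results.

\begin{Theorem}\label{thm:ESS}
\begin{enumerate}
\item \textup{(\cite{ESS,Sere})} A suitable solution with $U\in L^\infty_tL^3$ is bounded near the space-time origin.
\item \textup{(\cite{RS}, \cite[Section~2]{AB1}, \cite[Appendix~A]{AB2})} Let $(U_n,\pi_n)$ be suitable and bounded in the above norms, with $U_n\to U$ in $L^3(\mathcal C)$ and $\pi_n\rightharpoonup\pi$ in $L^{3/2}(\mathcal C)$. If $U$ is bounded near the origin, then for large $n$ the $U_n$ are uniformly bounded in a fixed neighbourhood of the origin.
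\end{enumerate}
\end{Theorem}

Let $\mathcal T$ be the set of compactly supported solenoidal fields that belong to $W^{2,p}(\Oc)$ for all $p<\infty$ and vanish on $\partial\Oc$. Let $L^3_{\di}(\Oc)$ be the space of solenoidal $L^3$ fields with zero normal trace.

\begin{lem}\label{lem:liou}
There is $\varepsilon_0>0$ with the following property. Let $U:(-\infty,0]\to L^3_{\di}(\Oc)$ be bounded and weakly continuous, with $[U(t)]_\rho\le\varepsilon_0$ for all $t$ and all $\rho\le1$. Suppose that
\begin{equation}\label{veryweak}
\big[(U,\psi)\big]_{t_1}^{t_2}=\int_{t_1}^{t_2}(U,\Delta\psi+U\cdot\nabla\psi)\,dt\qquad(\psi\in\mathcal T,\ t_1<t_2\le0).
\end{equation}
Then $U=0$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the Stokes operator on $\Oc$. We use its $L^p$--$L^q$ smoothing, its maximal regularity, and the fact that the domain of $\mathcal A^{1/2}$ consists of the solenoidal fields in $W_0^{1,p}$ \cite{BM,GS}.

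By cutting off on large annuli and correcting with Bogovskii's operator, \eqref{veryweak} extends to all $\psi$ that lie in the domain of $\mathcal A$ in every $L^p$, $1<p<\infty$. Testing with backward Stokes flows, we find on each interval $(t_1,0)$ that
\[
U=U_1+U_2,\qquad U_1=e^{-(t-t_1)\mathcal A}U(t_1),\qquad U_2=\mathcal G(U\otimes U).
\]
Here $\mathcal GF$ solves the Stokes system with force $-\di F$ and zero data at $t_1$. Maximal regularity for $1+\mathcal A$ gives $\norm{e^{-t}\mathcal GF}_{L^2W^{1,p}}\lesssim\norm{e^{-t}F}_{L^2L^p}$, uniformly in $t_1$. In particular $U_2\in L^2W^{1,3/2}$.

Since $\norm{U_1(t)}_6\lesssim(t-t_1)^{-1/4}$, we have $U\otimes U_1\in L^2(L^{3/2}\cap L^2)$. By \eqref{FP}, for small $\varepsilon_0$ the map $w\mapsto\mathcal G(U\otimes w+U\otimes U_1)$ is a contraction for the weighted norms, both on $L^2W_0^{1,3/2}$ and on $L^2(W_0^{1,3/2}\cap H^1_0)$. Its fixed point in the first space is $U_2$. Hence $U_2\in L^2H^1_0$ and $U\otimes U\in L^2L^2$.

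These properties are inherited by $U^n=nU(n^2t,nX)$, which has the same $L^\infty L^3$ norm. Decompose $U^n$ as above with $t_1=-2$. The energy identity for $U_2^n$ reads
\[
\frac12\norm{U_2^n(t)}^2+\int_{-2}^t\norm{\nabla U^n_2}^2=\int_{-2}^t(U^n\cdot\nabla U_2^n,U_1^n)\le\int_{-2}^t\norm{U^n}_3\norm{\nabla U_2^n}\norm{U_1^n}_6 .
\]
So $U_2^n$ is bounded in $L^\infty L^2\cap L^2H^1$, and $U^n\cdot\nabla U^n$ is bounded in $L^2L^{6/5}+L^{3/2}L^{3/2}$. By maximal regularity, $\pt U_2^n$, $\nabla^2U_2^n$ and the associated pressure gradient are bounded in the same space. The corresponding quantities for $U_1^n$ are bounded in $L^\infty(-1,0;L^3)$.

We may therefore multiply the equation by $U^n$ times a cut-off, which gives the local energy equality. Thus the $U^n$ are suitable in $\mathcal C$, with uniform bounds. By the Aubin--Lions lemma a subsequence converges in $L^3(\mathcal C)$, and the limit is a suitable solution in $L^\infty L^3$. Theorem~\ref{thm:ESS} gives $|U^n|\le C$ in a fixed neighbourhood of the origin along this subsequence. This means that $|U|\le C/n$ on sets that exhaust $(-\infty,0)\times\Oc$.
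\end{proof}

\section{Proof of the main results}

\subsection{The set-up}
In this section $(u,\eta)$ is as in Theorem~\ref{thm:1}, and $v$ is the Piola transform of $u$. After decreasing $r$ we may assume that $2/r+3/q=1$. Constants may depend on $\norm u_{L^rL^q}$. H\"older's inequality gives, for every $w$,
\begin{equation}\label{holder}
\norm{\,|u||w|\,}\le\norm u_q\norm w^{1-3/q}\norm w_6^{3/q}.
\end{equation}

\subsection{A-priori estimates for the plate}

\begin{prop}\label{pro:slope}
For every $t_1>0$ there is $\sigma>0$ such that \eqref{G} holds on $(t_1,T)$. Under \eqref{data} one may take $t_1=0$.
\end{prop}

\begin{proof}
Let $\rho$ be small, $I=(t-2\rho,t)\subset(0,T)$ and $\ell=\log^{1/2}(1/\rho)$. By \eqref{log}, \eqref{equi} and Jensen's inequality, on $I$ we have
\begin{equation}\label{ell}
L_N\lesssim\ell\ \text{ for }N\le\frac1\rho,\qquad\int_IL\,dt\lesssim\rho\ell,\qquad L(t')\lesssim\ell\ \text{ whenever }Z(t')^2\lesssim\frac1\rho .
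\end{equation}
Steps 1 and 2 use no property of $\ell\ge1$ other than \eqref{ell} and the smallness of $\ell\rho$.

\emph{Step 1: comparison with a free plate.} Let $t_0\in I$ be a time from which \eqref{energy} holds, at which $u$ satisfies the boundary conditions, and at which $Z_0:=Z(t_0)$ satisfies $Z_0^2\lesssim1/\rho$. We claim that
\begin{equation}\label{forward}
\Dc((t_0,t))\lesssim\ell^{3/2}\rho Z_0^2 .
\end{equation}
Choose a dyadic $N_0$ with $N_0\le(\ell\rho)^{-1}<2N_0$. Let $\zeta$ solve $\Pc\zeta=0$, with data at $t_0$ given by the projection of $(\eta,\pt\eta)(t_0)$ onto $|k|\le N_0$. For times after $t_0$,
\[
\norm{\pt\zeta}_{H^{1/2}}+\norm{\pt^2\zeta}_{H^{-3/2}}\lesssim Z_0 .
\]
The field $u^\circ=(u-E\pt\eta)(t_0)$ is solenoidal and has zero trace, and we extend it by zero. By Lemma~\ref{lem:ext}(1), $\norm{\nabla u^\circ}^2\lesssim\ell Z_0^2$. We compress it vertically, as in \cite{CDEG}:
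\[
\tilde u(x,y)=\big(\mu(u^\circ)',u_3^\circ\big)(x,\mu y),\qquad\mu=1+C\rho^{1/2}.
\]
This field is solenoidal, and $\norm{\nabla\tilde u}+\rho^{-1/2}\norm{\tilde u-u^\circ}\lesssim\norm{\nabla u^\circ}$. Agmon's inequality gives $\norm{\eta(t')-\eta(t_0)}_\infty\lesssim|t'-t_0|^{1/2}$. So, for large $C$, $\tilde u$ vanishes on the plate throughout $I$.

Apply Lemma~\ref{lem:rel} with $W=\tilde u+E\pt\zeta$. By Lemma~\ref{lem:ext}, with $\Theta$ associated to $\xi=\pt\zeta$,
\[
\Er(t_0)\lesssim(\rho\ell+N_0^{-1})Z_0^2\lesssim\rho\ell Z_0^2,\qquad\norm{\nabla W}+\norm{\pt\Theta}\lesssim\ell^{1/2}Z_0 .
\]
We bound $\Rc$ by \eqref{curl}, \eqref{holder} and Lemma~\ref{lem:trace}:
\[
|\Rc|\lesssim\ell^{1/2}Z_0\norm{\nabla w}+LN_0^{1/2}Z_0\norm b+\ell^{1/2}Z_0L^{1/4}\norm u_q\norm w^{1-3/q}\norm{\nabla w}^{3/q}.
\]
Let $\Yc^2=\sup_{(t_0,t)}\Er+\int_{t_0}^t\norm{\nabla w}^2$. We have $\frac12+\frac1r+\frac3{2q}=1$, and $\int_IL^{1/2}\lesssim\rho\ell^{1/2}$ by \eqref{ell}. Hence
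\[
\int_{t_0}^t|\Rc|\lesssim\big(\ell^{1/2}\rho^{1/2}+\rho\ell N_0^{1/2}+\ell^{3/4}\rho^{1/2}\big)Z_0\Yc\lesssim\ell^{3/4}\rho^{1/2}Z_0\Yc .
\]
Thus $\Yc^2\lesssim\ell^{3/2}\rho Z_0^2$. Since $u=w+W$, this proves \eqref{forward}.

\emph{Step 2: hole filling.} Put $g(\rho)=\Dc((t-\rho,t))+\rho^{1/2}$. By \eqref{equi} we can choose $t_0\in(t-2\rho,t-\rho)$ as in Step 1, with
\[
\rho Z_0^2\lesssim\Dc((t-2\rho,t-\rho))+\rho^{1/2}\lesssim g(2\rho)-g(\rho).
\]
Then \eqref{forward} gives $g(\rho)\lesssim\ell^{3/2}(g(2\rho)-g(\rho))$, and therefore
\begin{equation}\label{hole}
g(\rho)\le(1-c\,\ell^{-3/2})\,g(2\rho).
\end{equation}

\emph{Step 3: two iterations.} For $\rho=2^{-j}$ we have $\ell^{3/2}\approx j^{3/4}$. Iterating \eqref{hole} yields $g(2^{-j})\lesssim\exp(-cj^{1/4})$, uniformly for $t\in[t_1/2,T]$. By \eqref{tail},
\[
e_{2^j}(t)\lesssim j\exp(-cj^{1/4}),
\]
which is summable in $j$. Bernstein's inequality gives $\norm{\nabla P_N\eta}_\infty\lesssim e_N$. Hence $L$ is bounded on $[t_1/2,T]$.

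For $t\ge t_1$ and small $\rho$, \eqref{ell} now holds with $\ell=1$. So \eqref{hole} gives $g(\rho)\lesssim\rho^{\beta}$ for some $\beta>0$. By \eqref{tail}, $e_N$ decays like a power of $N$ on $[t_1,T]$. This is \eqref{G}.

Under \eqref{data}, $Z(0)$ is finite. If $t\le2\rho$, Step 1 with $t_0=0$ gives $\Dc((0,t))\lesssim\ell^{3/2}\rho$, and \eqref{hole} again follows. Also $e_N(0)\lesssim N^{-1}$. So Step 3 is uniform on $[0,T]$.
\end{proof}

From now on we work on intervals on which \eqref{G} holds, so that Subsection~\ref{ss:lin} applies. On such intervals $v\in\bE\cap L^rL^q$ and, by \eqref{K},
\begin{equation}\label{sub}
K\pt\eta,\ \nabla^2\varphi,\ d\nabla^3\varphi\in L^\infty_tL^{3/(1-\sigma)}(\Omega).
\end{equation}
In particular $v\otimes\Kc v\in L^2L^2$, and $\Nc(v,v)\in L^2V'$.

\subsection{A criterion for smoothness}

\begin{prop}\label{pro:smooth}
Let $I=(t_1,t_2)$ with $0<t_1<t_2\le T$. Suppose that for every $\varepsilon>0$ there is $C_\varepsilon$ such that
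\begin{equation}\label{small}
\norm{\,|v||w|\,}_{L^2(I\times\Omega)}\le\varepsilon\norm w_{\bE(I)}+C_\varepsilon\norm w_{L^2(I\times\Omega)}\qquad\text{for all }w\in\bE(I).
\end{equation}
Then the solution is $C^\infty$ up to the boundary for $t\in(t_1,t_2]$. Condition \eqref{small} holds whenever $v\in L^{r_1}(I;L^{q_1})$ with $2/r_1+3/q_1\le1$ and $r_1<\infty$.
\end{prop}

\begin{proof}
For the last assertion, note that $v1_{|v|>n}\to0$ in $L^{r_1}L^{q_1}$ and apply H\"older's inequality as in \eqref{holder}. By \eqref{sub} the same argument applies to $K\pt\eta$. So \eqref{small} also holds for $\Kc v$.

Let $\chi$ vanish for $t\le t_1$ and near $t_1$, and equal $1$ near $t_2$. By \eqref{flat} and \eqref{loc},
\begin{equation}\label{duh}
\chi v=\Sc_\bB G+\Sc F^\chi-\chi'E_0\eta^\circ,\qquad G=\chi\,v\otimes\Kc v .
\end{equation}
We say that \emph{level $s$ holds} if $(v,\eta)\in\Vc^s\times\Hc^{s+5/2}$ on $(t',t_2)$ for every $t'>t_1$. Level $0$ holds by Proposition~\ref{pro:lin}. By \eqref{locreg}, the last two terms in the formula for $\chi v$ then belong to $\Vc^{s_*}$.

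\emph{Step 1: a level $s>1/2$ holds.} All norms are taken on $(-\infty,t_2)$. Put
\[
\alpha_n=\sup\norm{\delta_h(\chi v)}_\bE,\qquad\beta_n=\sup\norm{\delta_hG},
\]
with suprema over $|h|\le2^{-n}$, $h_0\le0$. Both sequences are bounded. For small $h$,
\[
\delta_hG=\delta_h(\chi v)\otimes T_h\Kc v+v\otimes\Kc\delta_h(\chi v)-(\delta_h\chi)\,v\otimes T_h\Kc v .
\]
Level $0$ gives $\norm{\delta_h(\chi v)}\lesssim|h|$. So \eqref{small} implies
\begin{equation}\label{beta}
\beta_n\le C\varepsilon\alpha_n+C_\varepsilon2^{-n}.
\end{equation}
Let $G_n$ be the mollification of $G$ at parabolic scale $2^{-n}$, with a kernel supported in the above set of shifts. Only past values of $G$ are used. We have $G_0\in\Hc^2$ and
\[
\norm{G-G_n}\le\beta_n,\qquad\norm{G_{j+1}-G_j}_{\Hc^s}\lesssim2^{js}\beta_j\quad(0\le s\le2).
\]
Insert $G=G_0+\sum_{j<n}(G_{j+1}-G_j)+(G-G_n)$ into \eqref{duh}. For the last piece use $\Sc_\bB:L^2\to\bE$. For the others use $\Sc_\bB:\Hc^{s_*}\to\Vc^{s_*}$ and \eqref{diff}. With $C$ independent of $\varepsilon$, this gives
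\[
\alpha_n\le C2^{-ns_*}+C\sum_{j\le n}2^{-(n-j)s_*}\beta_j .
\]
Fix $s_1\in(\frac12,s_*)$ and let $\alpha_n^*=\max_{j\le n}2^{js_1}\alpha_j$. Together with \eqref{beta} we get $\alpha^*_n\le C\varepsilon\alpha_n^*+C_\varepsilon$. For small $\varepsilon$ it follows that $\alpha_n+\beta_n\lesssim2^{-ns_1}$. Hence $G\in\Hc^s$ for $s<s_1$. By Proposition~\ref{pro:lin}, these levels hold.

\emph{Step 2: all levels hold.} Suppose that level $s>1/2$ holds. Case (b) then applies with $m=s+3/2$, so every $s'<s+1/2$ is admissible. Let $s<s'<\min(2s-\frac12,s+\frac12)$. Then $G\in\Hc^{s'}$ by \eqref{prod} and $F^\chi\in\Fc^{s'}$ by \eqref{locreg}. So level $s'$ holds. The available gain does not decrease with $s$, and we reach every level.

\emph{Step 3: normal derivatives.} On $(t_1,t_2]$, the functions $\eta$ and $\varphi$ are now smooth. The field $v$ is smooth in $(t,x)$ with values in $H^1(0,1)$, and hence locally bounded. For each $t$, $u(t)$ solves the stationary Stokes system in a smooth domain, with smooth boundary values and force $-\pt u-u\cdot\nabla u$.

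Suppose that $v\in C^\infty_tH^n$ for some $n\ge1$. Pulled back by $\Phi$, this force lies in $C^\infty_tH^{n-1}$. The pulled-back Stokes operators are isomorphisms that depend smoothly on $t$. So $v\in C^\infty_tH^{n+1}$, and the pressure gradient lies in $C^\infty_tH^{n-1}$. By induction $u$ and $\nabla\pi$ are smooth. The additive function of time in $\pi$ is fixed by the mean of the plate equation, and it is smooth as well.
\end{proof}

This proves Theorem~\ref{thm:1} for $q>3$.

\subsection{Starting from a regular time}
For the endpoint and for uniqueness we need regularity immediately after a given time.

\begin{lem}\label{lem:start}
Let \eqref{G} hold on $(t_0,T)$ and let $s\in[\frac12,s_*]$. Assume that $v(t_0)\in V$, $\Tr v(t_0)=\pt\eta(t_0)\in H^s$ and $\eta(t_0)\in H^{2+s}$. Then $(v,\eta)\in\Vc^s\times\Hc^{s+5/2}$ on $(t_0,t_0+\delta)$ for some $\delta>0$.
\end{lem}

\begin{proof}
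\emph{Step 1: removing the data.} This step is valid for every admissible $s\in[\frac12,1)$. Let $\zeta^\flat$ solve $\Pc\zeta^\flat+(-\Delta)^{1/2}\pt\zeta^\flat=0$ with the data of $\eta$ at $t_0$, and put
\[
v^\flat=E_0\pt\zeta^\flat+e^{(t-t_0)\Delta_x}\big(v-E_0\pt\eta\big)(t_0).
\]
The energy of the $k$-th mode of $\zeta^\flat$ decays at least like $e^{-c|k|(t-t_0)}$, and each time derivative costs at most a factor $C|k|^2$. Summing over the modes, we find on $(t_0,T)$ that
\[
\zeta^\flat\in\Hc^{s+5/2},\qquad v^\flat\in\Vc^s,\qquad\pt v^\flat\in L^2_{t,z}H^{-1}_x .
\]
Let $F^\flat=\Lc(v^\flat,\zeta^\flat)$ on $(t_0,T)$. By \eqref{dtM} it lies in $L^2V'$. By Lemma~\ref{lem:comm} it has the form \eqref{forces}, with $F_0=\bA Dv^\flat$, $f=\pt(Mv^\flat)$ and $g=-(-\Delta)^{1/2}\pt\zeta^\flat$. The exponents $s$, $s-1$ and $s-\frac12$ lie in $(-1,1)$. So the extension of $F^\flat$ by zero to $t<t_0$ belongs to $\Fc^s$.

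The pair $(v-v^\flat,\eta-\zeta^\flat)$ has zero data. By \eqref{weak}, its extension by zero solves the equation across $t_0$. Uniqueness in Proposition~\ref{pro:lin} gives, on $(t_0,T)$,
\begin{equation}\label{duh0}
v=v^0+\Sc_\bB(1_{t>t_0}\,v\otimes\Kc v),\qquad v^0=v^\flat-\Sc F^\flat\in\Vc^s .
\end{equation}

\emph{Step 2: a regular solution of \eqref{duh0}.} Let $1_\delta$ be the indicator function of $I_\delta=(t_0,t_0+\delta)$. By \eqref{prod}, the bilinear maps
\[
B_\delta(w_1,w_2)=\Sc_\bB(1_\delta w_1\otimes\Kc w_2)
\]
are bounded on $\Vc^s$, uniformly in $\delta$.

The operator norms of $B_\delta(v^0,\cdot)$ and $B_\delta(\cdot,v^0)$ tend to zero with $\delta$. By density it is enough to check this when $v^0$ has bounded spectrum. In that case the products are bounded in $\Hc^{s'}$ for some $s'\in(s,1)$, and the norm of multiplication by $1_\delta$ from $\Hc^{s'}$ to $\Hc^s$ tends to zero.

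For small $\delta$, the contraction principle in a small ball around $v^0$ gives $\tilde v\in\Vc^s$ with $\tilde v=v^0+B_\delta(\tilde v,\tilde v)$.

\emph{Step 3: identification.} On $I_\delta$ the difference $\bar v=v-\tilde v$ equals $\Sc(\Nc(\bar v,v)+\Nc(\tilde v,\bar v))$. In $\skp{\Nc(\bar v,v)}{\bar v}$, the only term that does not contain $K\pt\eta$ is
\[
(A\bar v,v\cdot\nabla(A\bar v))=\frac12\int_\omega\pt\eta\,|\Tr\bar v|^2dx .
\]
By \eqref{G}, \eqref{sub} and the Sobolev embeddings, $|\skp{\Nc(\bar v,v)}{\bar v}|\lesssim\norm{\bar v}_{H^{1-\sigma}}\norm{\bar v}_{H^1}$. For the other term we use $\bE\subset L^{10/3}_{t,x,z}$ and $\tilde v\in L^5$, which holds by \eqref{emb}. Now \eqref{linen} gives, for $\delta'\le\delta$,
\[
\norm{\bar v}^2_{\bE(I_{\delta'})}\lesssim\big(\delta'^{\,\sigma/2}+\norm{\tilde v}_{L^5(I_{\delta'}\times\Omega)}\big)\norm{\bar v}^2_{\bE(I_{\delta'})}.
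\]
So $v=\tilde v$ on $I_{\delta'}$ for small $\delta'$. The regularity of $\eta-\zeta^\flat$ follows from Proposition~\ref{pro:lin}(2).
\end{proof}

\subsection{The endpoint (Proof of Theorem~\ref{thm:1})}
Let $u\in L^\infty L^3$. We regard $u(t)$ as a function on $\R^3$ that is periodic in $x$ and vanishes outside the fluid.

\begin{prop}\label{pro:blow}
Let $0<t_1<t_2\le T$ and let the solution be smooth on $[t_1,t_2)$. For every $\varepsilon>0$ there is $\rho_0>0$ such that $[u(t)]_\rho\le\varepsilon$ for all $t\in[t_1,t_2)$ and $\rho\le\rho_0$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of scales.} Suppose that the assertion fails for some $\varepsilon\le\varepsilon_0$. The function
\[
\rho\mapsto\max\{[u(t)]_\rho:\ t_1\le t\le t_2-1/n\}
\]
is continuous and tends to $0$ with $\rho$. For large $n$ there is therefore a smallest $\rho_n$ at which it equals $\varepsilon$, and $\rho_n\to0$. Let this value be attained at time $t^n$ on the ball $B_{\rho_n}(X_n)$. Then $t^n\to t_2$, because $u$ is bounded on compact subintervals.

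After passing to a subsequence there are two cases. If the distance of $X_n$ from the boundary is $O(\rho_n)$, let $X_n'$ be a nearest boundary point. If this distance divided by $\rho_n$ tends to infinity, let $X_n'=X_n$. Put
\[
U_n(t,X)=\rho_nu(t^n+\rho_n^2t,X_n'+\rho_nX),\qquad-(t^n-t_1)\rho_n^{-2}\le t\le0 .
\]
The functions $U_n(t)$ are bounded in $L^3$ over one period, and $[U_n(t)]_\rho\le\varepsilon$ for $\rho\le1$. Moreover, $U_n(0)$ has $L^{5/2}$ norm $\varepsilon$ on a unit ball at bounded distance from the origin.

\emph{Step 2: the limit equation.} We show that, along a subsequence, the rescaled domains tend to a fixed set $\Oc$, which is $\R^3$ or a half-space. We also show that $U_n$ satisfies \eqref{veryweak} for each $\psi\in\mathcal T$, up to an error that tends to zero. In the interior case and at the bottom this is immediate, since $\psi$ itself is a test function for large $n$.

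So let $X_n'=(x_n,\eta(t^n,x_n))$ lie on the plate. For $z\le0$ put $d=|z|$ and
\[
\varphi_n(t,x,z)=\rho_n^{-1}\big(\varphi(t^n+\rho_n^2t,x_n+\rho_nx,1+\rho_nz)-\eta(t^n,x_n)\big).
\]
By \eqref{G}, $\nabla\varphi$ is H\"older continuous and $\norm{\eta(t)-\eta(t')}_\infty\lesssim|t-t'|^{(1+\sigma)/2}$. Along a subsequence, $\varphi_n$ and $\nabla\varphi_n$ therefore converge locally uniformly, and the limit $\varphi_\infty$ is linear in $(x,z)$ and independent of $t$. The corresponding map sends $\{z<0\}$ onto a half-space $\Oc$.

The function $d\nabla^2\varphi_n$ is bounded. The $L^\infty_tL^3$ norms of the quantities in \eqref{sub} are invariant under the rescaling, and $3/(1-\sigma)>3$. Hence
\[
\nabla^2\varphi_n,\ \ d\nabla^3\varphi_n,\ \ \pt\varphi_n,\ \ d\nabla\pt\varphi_n\ \to0\qquad\text{in }L^\infty_tL^3_{\mathrm{loc}} .
\]
In the same way, $\pt\eta\in L^\infty_tL^{2/(1-\sigma)}$ implies that the boundary values of $U_n$ tend to zero in $L^\infty_tL^2_{\mathrm{loc}}$.

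Given $\psi\in\mathcal T$, pull it back with the Piola transform of $\varphi_\infty$. The result is Lipschitz and bounded by $Cd$. Push it forward with the Piola transform of $\varphi_n(t)$ to obtain $\psi_n$. This field is solenoidal, vanishes on the rescaled plate and has a uniformly bounded gradient. Take derivatives inside the domains and extend them by zero. The chain rule and the above limits give
\[
\nabla^i\psi_n\to\nabla^i\psi\quad(i=0,1,2),\qquad\pt\psi_n\to0\qquad\text{in }L^3,
\]
locally uniformly in $t$. Insert $(\psi_n,0)$ into the rescaled form of \eqref{weak} and integrate the viscous term by parts. The boundary integral tends to zero, and the claim follows.

\emph{Step 3: compactness.} Fix $t$. Every weak limit point of $U_n(t)$ lies in $L^3$ and vanishes outside $\Oc$. It is solenoidal in $\R^3$, because the boundary values tend to zero. So it belongs to $L^3_{\di}(\Oc)$, and it is determined by its action on solenoidal fields $\psi\in C_c^\infty(\Oc)$. For such $\psi$ the functions $(U_n(\cdot),\psi)$ are uniformly Lipschitz on bounded intervals. Along a subsequence we thus have $U_n(t)\rightharpoonup U(t)$ for \emph{every} $t\le0$, and $U$ is weakly continuous.

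In the interior,
\[
(\pt-\Delta)\curl U_n=-\curl\di(U_n\otimes U_n).
\]
Multiply $\curl U_n$ by a cut-off that is supported in $\Oc$ and vanishes for early times. The product solves a heat equation whose right-hand side is bounded in $L^\infty_tH^{-2,3/2}$. By Duhamel's formula it is bounded in $L^\infty_tH^{-1/2,3/2}$. Since $\di U_n=0$, the sequence $U_n(t)$ is bounded in $H^{1/2,3/2}_{\mathrm{loc}}(\Oc)$ for every $t\le0$.

By the $L^3$ bound, thin layers along $\partial\Oc$ contribute little to local $L^{5/2}$ norms. Hence $U_n(t)\to U(t)$ in $L^{5/2}_{\mathrm{loc}}(\R^3)$ for every $t\le0$. In particular $U(0)\ne0$. By dominated convergence $U$ satisfies \eqref{veryweak}, and it meets all other hypotheses of Lemma~\ref{lem:liou}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Only the case $q=3$ remains. By \eqref{equi}, almost every $t_0\in(0,T)$ satisfies the hypotheses of Lemma~\ref{lem:start} with $s=1/2$. Then $v\in L^5((t_0,t_0+\delta)\times\Omega)$ by \eqref{emb}. By Proposition~\ref{pro:smooth} the solution is smooth on $(t_0,t_0+\delta]$.

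Let $t_2\le T$ be maximal such that the solution is smooth on $(t_0,t_2)$, and fix $t_1\in(t_0,t_2)$. The maps $\Phi(t)$ are uniformly bi-Lipschitz on $(t_1,T)$. So Proposition~\ref{pro:blow} and \eqref{FP}, applied after extending $w$ across $\partial\Omega$, give \eqref{small} on $(t_1,t_2)$. Hence the solution is smooth on $(t_0,t_2]$.

If $t_2<T$, Lemma~\ref{lem:start} applies at $t_2$ and gives \eqref{small} on some interval $(t_2,t_2+\delta)$. Then \eqref{small} holds on $(t_1,t_2+\delta)$, and Proposition~\ref{pro:smooth} contradicts the maximality of $t_2$. So $t_2=T$. Since $t_0$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\subsection{The stability estimate (Proof of Theorem~\ref{thm:2})}
We denote the solution of Theorem~\ref{thm:1} by $(u_2,\eta_2)$ and the other weak solution by $(u_1,\eta_1)$. The same $\kappa$ is used for both, and the associated quantities carry the indices $1$ and $2$.

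\emph{Step 1: behaviour at $t=0$.} By Proposition~\ref{pro:slope}, \eqref{G} holds for $\eta_2$ on $(0,T)$. Lemma~\ref{lem:start} and Theorem~\ref{thm:1} give $(v_2,\eta_2)\in\Vc^s\times\Hc^{s+5/2}$ on $(0,T)$ for $s=s_*$. Step 2 in the proof of Proposition~\ref{pro:smooth}, with \eqref{duh0} in place of \eqref{duh}, raises this to every $s<1$. Bernstein's inequality then gives
\begin{equation}\label{v2}
v_2\in C([0,T];L^3),\qquad Dv_2\in L^3_tL^2_zL^3_x\cap L^5_tL^2 .
\end{equation}
Apply the same step once more, using \eqref{duh} with $s=9/10$, $s'=6/5$ and a cut-off that rises on $(\rho/2,\rho)$. The bounds depend on finitely many derivatives of the cut-off. So $\norm{v_2}_{H^{11/10}(\rho,T;L^2)}\lesssim\rho^{-n}$ for some $n$.

We interpolate this with $v_2\in H^{1-\varepsilon}(0,T;L^2)$. For small $\varepsilon$ we obtain $\norm{v_2}_{H^{1+\varepsilon}(\rho,T;L^2)}\lesssim\rho^{-1/4}$. Summing over dyadic $\rho$, we find
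\begin{equation}\label{dtv2}
t^{1/2}\pt v_2\in L^p(0,T;L^2)\qquad\text{for some }p>2 .
\end{equation}

\emph{Step 2: the relative energy.} As in \cite{SS}, we move the regular solution to the domain of the weak one. Put
\[
W=(A_1v_2)\circ\Phi_1^{-1},\qquad\zeta=\eta_2,\qquad\bar v=v_1-v_2 .
\]
Since $v_2$ is smooth for $t>0$, $(W,\pt\zeta)$ is a test pair for $(u_1,\eta_1)$ on each $[t',T_1]$ with $t'>0$.

Weak continuity and \eqref{energy} show that both solutions attain their data strongly in the energy norm. Together with \eqref{v2} this gives $\Er(t')\to0$ as $t'\to0$. Also $\mathfrak d(t',t)\le\Ec(0)-\Ec(t')\to0$. By Lemma~\ref{lem:rel},
\begin{equation}\label{rel0}
\Er(t)+\int_0^t\norm{\nabla w}^2\le\int_0^t|\Rc| .
\end{equation}
For $i=1,2$ define
\begin{align*}
\mathcal B_i&=\big(J_i\pt(A_iv_2)+(v_2-\pt\varphi_i\ez)\cdot\nabla(A_iv_2),A_i\bar v\big)+(\bA_iDv_2,D\bar v)\\
&=(M_i\pt v_2,\bar v)+(\bA_iDv_2,D\bar v)+\big(\mathbb C_i\big((v_2,K\pt\eta_i)\otimes Dv_2\big),\bar v\big).
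\end{align*}
Here $\mathbb C_i$ is a fixed array of coefficients evaluated at $Y_i$. The equation of the second solution, tested with $\bar v$, reads $\mathcal B_2+(\Pc\eta_2,\Tr\bar v)=0$. Since $u_1=W+w$ and $w\circ\Phi_1=A_1\bar v$, we get
\[
\Rc=\mathcal B_1-\mathcal B_2+(w\cdot\nabla W,w).
\]

Let $\Yc(t)^2=\sup_{(0,t)}\Er$ and $\bar Y=Y_1-Y_2$. We have $\norm{(\eta_1-\eta_2)(t)}\lesssim t\Yc$ and $\norm{(\eta_1-\eta_2)(t)}_{H^2}\lesssim\Yc$. So \eqref{K} and \eqref{Y} give
\[
\norm{\bar Y}_{L^\infty_zL^6_x}+\norm{K\pt(\eta_1-\eta_2)}_3\lesssim\Yc,\qquad\norm{\bar Y}_3\lesssim\norm{\eta_1-\eta_2}_{H^1}\lesssim t^{1/2}\Yc .
\]
Let $L$ now denote the sum of the slope bounds of the two solutions, and let $n$ denote a fixed exponent that may change from line to line. Then $\norm{\bar v}_6+\norm{D\bar v}\lesssim L^n\norm{\nabla w}$, and differences of coefficients are bounded by $CL^n|\bar Y|$. The functions $v_2$ and $K\pt\eta_i$ are bounded in $L^3$. H\"older's inequality therefore yields
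\begin{align*}
|\mathcal B_1-\mathcal B_2|&\lesssim L^n\big(t^{1/2}\norm{\pt v_2}+\norm{Dv_2}_{L^2_zL^3_x}\big)\Yc\norm{\nabla w},\\
|(w\cdot\nabla W,w)|&\lesssim L^n\norm{Dv_2}\,\Yc^{1/2}\norm{\nabla w}^{3/2}.
\end{align*}
By Young's inequality and \eqref{rel0},
\[
\Yc(t)^2\lesssim\int_0^tL^n\big(t'\norm{\pt v_2}^2+\norm{Dv_2}^2_{L^2_zL^3_x}+\norm{Dv_2}^4\big)\Yc^2\,dt' .
\]
By \eqref{v2} and \eqref{dtv2}, the bracket belongs to $L^{p}(0,T_1)$ for some $p>1$. By Proposition~\ref{pro:plate}, every power of $L$ is integrable. Gronwall's lemma gives $\Yc=0$. Thus $\eta_1=\eta_2$, hence $W=u_2$ and $u_1=u_2$. This proves Theorem~\ref{thm:2}.\qed

\begin{thebibliography}{99}

\bibitem{AB1} D.~Albritton and T.~Barker, \emph{On local Type I singularities of the Navier--Stokes equations and Liouville theorems}, J. Math. Fluid Mech. 21 (2019); arXiv:1811.00502.

\bibitem{AB2} D.~Albritton and T.~Barker, \emph{Localised necessary conditions for singularity formation in the Navier--Stokes equations with curved boundary}, J. Differential Equations 269 (2020); arXiv:1811.00507.

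\bibitem{AMM} G.~Avalos, D.~McKnight and S.~McKnight, \emph{Gevrey regularity for a fluid-structure interaction model}, arXiv:2408.12000.

\bibitem{BT} M.~Badra and T.~Takahashi, \emph{Gevrey regularity for a system coupling the Navier--Stokes system with a beam equation}, SIAM J. Math. Anal. 51 (2019).

\bibitem{BA} A.~Beurling and L.~Ahlfors, \emph{The boundary correspondence under quasiconformal mappings}, Acta Math. 96 (1956).

\bibitem{BM} W.~Borchers and T.~Miyakawa, \emph{$L^2$ decay for the Navier--Stokes flow in halfspaces}, Math. Ann. 282 (1988).

\bibitem{BMSS} D.~Breit, P.~R.~Mensah, S.~Schwarzacher and P.~Su, \emph{Ladyzhenskaya--Prodi--Serrin condition for fluid-structure interaction systems}, arXiv:2307.12273.

\bibitem{BMSS2} D.~Breit, P.~R.~Mensah, S.~Schwarzacher and P.~Su, \emph{Well-posedness theorems in fluid-structure interaction: perfectly elastic shells}, arXiv:2605.14357.

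\bibitem{CDEG} A.~Chambolle, B.~Desjardins, M.~J.~Esteban and C.~Grandmont, \emph{Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate}, J. Math. Fluid Mech. 7 (2005).

\bibitem{CF} F.~Chiarenza and M.~Frasca, \emph{A remark on a paper by C.~Fefferman}, Proc. Amer. Math. Soc. 108 (1990).

\bibitem{ESS} L.~Escauriaza, G.~Seregin and V.~\v Sver\'ak, \emph{$L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness}, Russian Math. Surveys 58 (2003).

\bibitem{GS} Y.~Giga and H.~Sohr, \emph{Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier--Stokes equations in exterior domains}, J. Funct. Anal. 102 (1991).

\bibitem{Gra} C.~Grandmont, \emph{Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate}, SIAM J. Math. Anal. 40 (2008).

\bibitem{GH} C.~Grandmont and M.~Hillairet, \emph{Existence of global strong solutions to a beam-fluid interaction system}, Arch. Ration. Mech. Anal. 220 (2016).

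\bibitem{Kap} S.~Kaplan, \emph{Abstract boundary value problems for linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa 20 (1966).

\bibitem{Lad} O.~A.~Ladyzhenskaya, \emph{Uniqueness and smoothness of generalized solutions of Navier--Stokes equations}, Zap. Nauchn. Sem. LOMI 5 (1967).

\bibitem{LR} D.~Lengeler and M.~R\r u\v zi\v cka, \emph{Weak solutions for an incompressible Newtonian fluid interacting with a Koiter type shell}, Arch. Ration. Mech. Anal. 211 (2014).

\bibitem{Liu} Y.~Liu, \emph{Global strong solutions without contact for a viscous fluid interacting with a purely elastic beam}, arXiv:2610.22090.

\bibitem{MS} B.~Muha and S.~Schwarzacher, \emph{Existence and regularity of weak solutions for a fluid interacting with a non-linear shell in three dimensions}, Ann. Inst. H. Poincar\'e C 39 (2022).

\bibitem{Pro} G.~Prodi, \emph{Un teorema di unicit\`a per le equazioni di Navier--Stokes}, Ann. Mat. Pura Appl. 48 (1959).

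\bibitem{RS} W.~Rusin and V.~\v Sver\'ak, \emph{Minimal initial data for potential Navier--Stokes singularities}, J. Funct. Anal. 260 (2011).

\bibitem{SS} S.~Schwarzacher and M.~Sroczinski, \emph{Weak-strong uniqueness for an elastic plate interacting with the Navier--Stokes equation}, SIAM J. Math. Anal. 54 (2022); arXiv:2003.04049.

\bibitem{SSu} S.~Schwarzacher and P.~Su, \emph{Existence of strong solutions for a perfect elastic beam interacting with Navier--Stokes equations}, arXiv:2308.04253.

\bibitem{See} R.~T.~Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. 15 (1964).

\bibitem{Sem} S.~Semmes, \emph{Quasiconformal mappings and chord-arc curves}, Trans. Amer. Math. Soc. 306 (1988).

\bibitem{Sere} G.~Seregin, \emph{On smoothness of $L_{3,\infty}$-solutions to the Navier--Stokes equations up to boundary}, Math. Ann. 332 (2005).

\bibitem{Ser} J.~Serrin, \emph{On the interior regularity of weak solutions of the Navier--Stokes equations}, Arch. Ration. Mech. Anal. 9 (1962).

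\bibitem{Wid} K.-O.~Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971).

\end{thebibliography}

\end{document}
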